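# The boundary of an Alexandrov space is an Alexandrov space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the boundary conjecture: the boundary of an Alexandrov space, with its length metric, has the same lower curvature bound as the space. We also show that concave functions lift along every noncollapsing sequence, with arbitrarily small loss of concavity.

## 1. Results

Alexandrov spaces are complete and finite-dimensional.

**Theorem 1.** *Let $X$ be an Alexandrov space of curvature $\ge\kappa$ and dimension at least $3$. Then every component of $\partial X$, with its induced length metric, has curvature $\ge\kappa$.*

Closed convex subsets of Alexandrov spaces are Alexandrov spaces, so the theorem covers all convex hypersurfaces.

**Previous results.** This conjecture goes back to the beginnings of the theory [BGP]; see [P07, §9]. It was known in the following cases:

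- convex hypersurfaces in space forms (Alexandrov, Milka);
- convex hypersurfaces in smooth Riemannian manifolds (Alexander–Kapovitch–Petrunin [AKP], sharpening a result of Buyalo);
- boundaries of orbit spaces and leaf spaces (Grove–Moreno–Petersen [GMP]).

Petrunin [P97] showed that the conclusion passes to noncollapsed limits, and that it fails for general extremal subsets. To my knowledge the conjecture was open in every dimension $\ge3$. I had no access to the literature, so this account and the references are from memory.

Nepechiy [N] constructed liftable approximations of $-\operatorname{dist}_p^2$, and hoped they would answer Petrunin's question whether convex hypersurfaces can be lifted. Combined with [AKP], such lifting is a route to Theorem 1 inside smoothable spaces. Our proof of Theorem 1 needs no smoothability. We also answer the lifting question for strongly convex hypersurfaces.

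**Theorem 2.** *Let $A_i\to A$ be a pointed Gromov–Hausdorff convergence of $n$-dimensional Alexandrov spaces of curvature $\ge-1$, with $\dim A=n$ and $\partial A=\emptyset$. Let $f$ be $\lambda$-concave near a compact set $K\subset A$. Then, for small $r>0$, there are $(\lambda+o(1))$-concave functions $f_i$ on $\{y\in A_i:\operatorname{dist}(y,K)<r\}$ converging uniformly to $f$.*

*In particular, if $\lambda<0$, $\max f>0$, and $C=\{f\ge0\}$ is compact and convex, then $\partial C$ is a limit of convex hypersurfaces in $A_i$.*

Here a convex set contains all shortest paths between its points.

**Idea of the proof of Theorem 1.** We reduce to the graph of a concave function and measure distance in the region above it. This distance violates Hessian comparison, but in at most one direction. We prove this for chains whose step length is limited by a convex function. Minimizing over the vertical variable removes the bad direction and produces semiconcave functions with the sharp constant (§5). Countably many such functions control the distance along any geodesic of the graph (§6).

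## 2. Background

Write $d_a=|a\,\cdot|$. Geodesics are constant-speed shortest paths. The vector $\log_xa\in T_x$ is the initial velocity of a geodesic from $x$ to $a$ parametrized on $[0,1]$. A locally Lipschitz function $h$ is *$\lambda$-concave* if $h''\le\lambda$ along unit-speed geodesics, and *semiconcave* if this holds locally for some $\lambda$.

We use the standard theory in [BGP, BBI, P07]. This includes globalization, splitting, and the equivalent forms of comparison. It also includes the fact that a Euclidean cone is locally nonnegatively curved off its apex exactly when its link has locally curvature $\ge1$.

In (A)–(D) and in §3, the space has curvature $\ge-1$ and no boundary.

**(A) Hinge comparison.** If $c$ is a geodesic from $x$ with velocity $v$, and $\xi$ is a direction from $x$ to $a\ne x$, then
$$d_a(c(t))\le |ax|-t\langle\xi,v\rangle+\tfrac{t^2}2\coth|ax|\,\big(|v|^2-\langle\xi,v\rangle^2\big)+O(t^3).\tag{1}$$
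The function $d_a^2/2$ is $(r\coth r)$-concave on $B(a,r)$, hence $2$-concave on $B(a,1)$. For $a,b\in B(x,r)$, the distance $|ab|$ is at most $\frac{\sinh r}{r}$ times the distance between $\log_xa$ and $\log_xb$.

**(B) Differentials and quasigeodesics** [P07]. Under blow-up at $x$, a semiconcave function $h$ converges to a concave homogeneous function $d_xh$ on $T_x$. For every $v\in T_x$ there is a curve $c$ from $x$, of speed $|v|$, such that
$$h(c(t))\le h(x)+t\,d_xh(v)+\lambda t^2|v|^2/2$$
for every $h$ that is $\lambda$-concave near $c([0,t])$.

**(C) Fermat's rule.** Call $d_xh$ *linear* if it equals $\langle\nabla h,\cdot\rangle$ with $\nabla h$ in the Euclidean factor of $T_x$. If $h_1,\dots,h_m$ are semiconcave and $\sum d_xh_j\ge0$, then every $d_xh_j$ is linear and $\sum\nabla h_j=0$.

Indeed, each $v$ has a polar vector $v^*$, for which $d_xh_j(v)+d_xh_j(v^*)\le0$ for all $j$ [P07, §1.3]. So the sum vanishes and each summand is affine. A nonconstant affine function on $T_x$ comes from an $\mathbb R$-factor [AB].

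**(D) Perelman's second differentiability theorem** ([Per]; see also [AmB, ZZ]). A semiconcave function $h$ is *twice differentiable* at almost every $x$. This means that $T_x$ is Euclidean and there is a quadratic form $\operatorname{Hess}h$ on $T_x$ such that
$$h(c(t))=h(x)+t\langle\nabla h,v\rangle+\tfrac{t^2}2\operatorname{Hess}h(v)+o(t^2)$$
for every geodesic $c$ from $x$, with velocity $v$. Such *geodesic vectors* $v$ are dense in $T_x$. The usual sum and chain rules follow.

**(E) Boundaries.** The double of $X$ has no boundary and has the same curvature bound (Perelman). A geodesic of $X$ either lies in $\partial X$ or has interior disjoint from it. The length metric of $\partial X$ is locally bi-Lipschitz to the restricted metric [PP].

If $X$ has curvature $\ge-1$, then $u=\sinh\operatorname{dist}_{\partial X}$ satisfies $u''\le u$ along unit-speed geodesics in $X\setminus\partial X$. If $X$ is two-dimensional with curvature $\ge1$, then $\partial X$ has length at most $2\pi$. For both facts see [P07, §3.3].

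## 3. Two second-order lemmas

The first is a form of Jensen's lemma. Related perturbation arguments in Alexandrov spaces are due to Petrunin and to Zhang–Zhu [ZZ].

**Lemma 3.1.** *Let $H$ be semiconcave with a local minimum at $x_0$, and let $Z$ be a null set. There are points $x_i\to x_0$ outside $Z$ at which $H$ is twice differentiable, $\nabla H\to0$, and $\operatorname{Hess}H\ge-o(1)$.*

*Proof.* Fix $0<\theta<1$ and a small closed ball about $x_0$ on which $H\ge H(x_0)$. For $a$ near $x_0$, choose a minimum point $x_a$ of $H_a=H+\theta d_a^2/2$ on this ball. Then $|ax_a|\le|ax_0|$. All the $H_a$ are $K$-concave near $x_0$, for a single $K\ge1$.

Let $x=x_a$ and $x'=x_{a'}$. By (C), $\log_xa$ lies in the Euclidean factor and $d_xH=\theta\langle\log_xa,\cdot\rangle$. So $v=\log_xa'-\log_xa$ is defined, and $d_xH_{a'}(v)\le-\theta|v|^2$. Using (B) with $t=\theta/K$, and then $d_{x'}H_{a'}=0$, we get
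$$\frac{\theta^2|v|^2}{2K}\le H_{a'}(x)-H_{a'}(x')\le\frac K2|xx'|^2 .$$
By (A), $|aa'|\le2|v|\le 2K|xx'|/\theta$.

Thus, as $a$ ranges over any small ball about $x_0$, the points $x_a$ form a set that is not null. Choose $x_a\notin Z$ at which $H$ is twice differentiable. There $|\nabla H|\le\theta$ and, by (A), $\operatorname{Hess}H\ge-2\theta$. Let $\theta\to0$. ∎

The second is a pointwise version of Petrunin's parallel transport [P98].

**Lemma 3.2.** *Suppose the distance $\ell$, as a function of two points, is twice differentiable at $(y,y')$, where $y\ne y'$. Let $e,e'$ be the initial and final unit velocities of a geodesic from $y$ to $y'$. Then $\nabla\ell=(-e,e')$, and there is a linear isometry $J:e'^\perp\to e^\perp$ such that*
$$\operatorname{Hess}\ell\,(\alpha e+\theta Ju,\ \alpha'e'+u)\le\big(\coth(t+\ell)-\theta^2\coth t\big)|u|^2$$
*for all $\alpha,\alpha'\in\mathbb R$, $u\perp e'$ and $t>0$, where $\theta=\sinh t/\sinh(t+\ell)$.*

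*Proof.* Apply the triangle inequality through the midpoint, and then (1). This gives the formula for $\nabla\ell$ and the bound
$$\operatorname{Hess}\ell(v,w)\le\coth(\ell/2)\,(|v^\perp|^2+|w^\perp|^2).$$
Equality holds at $(e,0)$ and $(0,-e')$. These vectors therefore lie in the kernel of the semidefinite difference of the two sides, and hence in the kernel of $\operatorname{Hess}\ell$. So
$$\operatorname{Hess}\ell(v,w)=\mathcal A(v^\perp)+\mathcal C(w^\perp)-2\langle v^\perp,\mathcal Bw^\perp\rangle$$
with $\mathcal B:e'^\perp\to e^\perp$ linear. By (1), the quadratic forms $\mathcal A,\mathcal C$ are at most $\coth\ell\,|\cdot|^2$.

Let $c,c'$ be geodesics from $y,y'$ with velocities $v,w$. Let $\xi_r$ be a direction from $y$ to $c'(r)$. Compare the expansion of $|c(r)c'(r)|-|yc'(r)|$ with (1) for $a=c'(r)$. This gives
$$\limsup_{r\downarrow0}\Big\langle v,\frac{\xi_r-e}{r}-\mathcal Bw^\perp\Big\rangle\le C|v|^2 .$$
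By scaling $v$, we may replace the right side by $0$. Choose finitely many geodesic vectors $v$ whose convex hull contains a neighborhood of $0$. It follows that $(\xi_r-e)/r\to\mathcal Bw^\perp$.

With $\ell_r=|yc'(r)|$, hinge comparison at $y$ gives
$$\cosh(r|w|)\le\cosh(\ell_r-\ell)+\tfrac12\sinh\ell\,\sinh\ell_r\,|\xi_r-e|^2 .$$
Hence $|\mathcal Bw^\perp|\ge|w^\perp|/\sinh\ell$, for all $w$ by density.

Let $J$ be the isometric factor in the polar decomposition of $\mathcal B$. Then $\langle Ju,\mathcal Bu\rangle\ge|u|^2/\sinh\ell$. The Hessian in the statement is therefore at most
$$\frac{(1+\theta^2)\cosh\ell-2\theta}{\sinh\ell}|u|^2=\big(\coth(t+\ell)-\theta^2\coth t\big)|u|^2.\qquad∎$$

## 4. The region above a concave graph

**Setting.** The space $A$ has curvature $\ge-1$ and no boundary. Points of $Y=A\times\mathbb R$ are written $y=(x,z)$. A bar denotes the horizontal part of a point or vector.

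Fix $o\in Y$ and $0<R\le\frac12$. Let $f:A\to\mathbb R$ have Lipschitz constant less than $L$ and be $(-\nu)$-concave on $B(\bar o,R)$, where $\nu>0$. Put
$$F=z-f(x),\qquad\Omega=\{F\ge0\},\qquad S=\{F=0\},\qquad V=B\Big(o,\frac{R}{10(L+1)}\Big).$$
Thus $F$ is convex on $B(o,R)$.

Replacing $z$ by $\max(z,f)$ along a geodesic shows that the length metric of $\Omega$ satisfies $d_\Omega(y,y')\le(L+1)|yy'|$. An *$\Omega$-geodesic* is a unit-speed shortest path of $\Omega$ with endpoints in $V$. It has length at most $R/5$ and lies in $B(o,R/4)$.

Off $S$, an $\Omega$-geodesic is a local geodesic of $Y$, so $F$ is convex along it. This has two consequences.

- An $\Omega$-geodesic with both ends in $S$ lies in $S$. So $d_S=d_\Omega$ on $S\cap V$.
- An $\Omega$-geodesic from a point off $S$ to a point of $S$ starts in a direction $\eta$ with $dF(\eta)<0$.

The lemmas of this section are variants of the generalized Liberman lemma and the first variation formula of [PP, P97].

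**Lemma 4.1.** *Let $\sigma:[0,T]\to\Omega$ be an $\Omega$-geodesic. Let $G(x,z)=g(x)+q(z)$, with $q$ a polynomial, be $\lambda$-concave near $\sigma$. Suppose $\langle\nabla G,\nabla F\rangle\ge0$ at all points of $S$ near $\sigma$ where $dG$ and $dF$ are both linear. Then $G\circ\sigma$ is $\lambda$-concave.*

*Proof.* Let $h=T/N$. Minimize
$$\sum_j\Big(\frac{|y_jy_{j+1}|^2}{2h}+\frac h2|y_j\,\sigma(jh)|^2+h^2G(y_j)\Big)$$
over chains $y_0=\sigma(0),y_1,\dots,y_N=\sigma(T)$ in a small compact neighborhood of $\sigma$ in $\Omega$. Let $c_N$ be a broken geodesic with $c_N(jh)=y_j$.

The minimum is at most $T/2+O(h)$. So the $c_N$ are equicontinuous. Any limit curve lies in $\Omega$ and thus has $\int|c'|^2\ge T$. Hence the middle term tends to zero, $c_N\to\sigma$ uniformly, and $\int|c_N'|^2\to T$. Lower semicontinuity on subintervals gives $|c_N'|^2dt\rightharpoonup dt$.

As a function of one inner vertex $y_j=(x,z)$, the sum has the form $H_1(x)+H_2(z)$, with $H_2$ smooth. For large $N$, minimality gives $\mu:=H_2'(z)\ge0$, with $\mu=0$ off $S$, and $d_xH_1+\mu\,d_xf\ge0$. By (C), $dG$ is linear at $y_j$, and so is $dF$ if $\mu>0$. Moreover, the vectors $c^\pm=h^{-1}\log_{y_j}y_{j\pm1}$ satisfy
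$$c^++c^-=-\mu\nabla F-h\log_{y_j}\sigma(jh)+h^2\nabla G.$$
So the jump $\langle\nabla G,c^++c^-\rangle$ of $(G\circ c_N)'$ is at most $o(h)$, uniformly in $j$. Between vertices, $(G\circ c_N)''\le\lambda|c_N'|^2$. Pass to the limit in distributions. ∎

In particular, $z$ is concave along every $\Omega$-geodesic $\gamma$. Define
$$P(\gamma)=-(z\circ\gamma)'(0^+)=\inf_{t>0}\frac{z(\gamma(0))-z(\gamma(t))}{t}.$$
The second formula shows that $P$ is upper semicontinuous under uniform convergence.

Fix $p\in S\cap V$, and put
$$d=d_\Omega(p,\cdot),\qquad W=\cosh d .$$
For a function $h$, let $\Gamma(h)$ denote its graph with the induced length metric.

**Lemma 4.2.** *Let $y=(x,z)\in S\cap V$ with $y\ne p$, and let $\Gamma=\Gamma(d_xf)$. Blow up at $y$ at scales $r_i\to0$.*

1. *If $y_i,y_i'\in S$ converge in the blow-up to $v,v'\in\Gamma$, then $d_S(y_i,y_i')/r_i\to d_\Gamma(v,v')$.*
2. *An $\Omega$-geodesic $\gamma$ from $y$ to $p$ subconverges to a ray $t\mapsto t\eta$ in $\Gamma$. The unit vector $\eta$ has vertical component $-P(\gamma)$. Along this subsequence, for $y_i\to v$ as above,*
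$$\limsup\frac{d(y_i)-d(y)}{r_i}\le b_\eta(v):=\lim_{t\to\infty}\big(d_\Gamma(t\eta,v)-t\big).$$

*If $d_xf$ is linear, then $b_\eta(v)=-\langle\eta,v\rangle$.*

*Proof.* The lower bound in 1 is semicontinuity of length. For the upper bound, raise a path in $\Gamma$ by $\delta$ and choose a fine chain along it. Lift the chain to $Y$ and join consecutive points by geodesics. For large $i$ these lie in $\Omega$. Connecting to $y_i$ and $y_i'$ costs $2\delta r_i$. Now use $d_S=d_\Omega$ and let $\delta\to0$.

By 1, a limit $c$ of $\gamma$ is $1$-Lipschitz and has $|c(t)|=d_\Gamma(0,c(t))=t$. So it is a radial ray. The inequality in 2 follows from
$$d(y_i)\le d(y)-tr_i+d_S(\gamma(tr_i),y_i).$$
Finally, if $d_xf$ is linear, then $\Gamma$ is convex in $T_yY$. ∎

**Lemma 4.3.** *For $y=(x,z)\in S\cap V$ with $y\ne p$, some $\Omega$-geodesic $\gamma$ from $y$ to $p$ satisfies*
$$P(\gamma)\le P_*:=\liminf_{t\downarrow0}\frac{d(x,z+t)-d(x,z)}t .$$

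*Proof.* The function $d(x,\cdot)$ is Lipschitz. So there are points $y_i=(x,z+t_i)$, with $t_i\downarrow0$, at which it has a derivative that is at most $P_*+o(1)$. Let $\gamma_i$ be an $\Omega$-geodesic from $y_i$ to $p$, with initial direction $\eta_i\in T_xA\times\mathbb R$. Since $y_i\notin S$, ordinary first variation shows that this derivative equals $P(\gamma_i)$.

Pass to a subsequence with $\gamma_i\to\gamma$ and $\eta_i\to\eta$. Then $d_yF(\eta)\le0$. It suffices to show that any blow-up direction $\eta'$ of $\gamma$ equals $\eta$.

Given $\delta>0$, tilt $\eta$ slightly downward and approximate by a geodesic direction. This gives a nearby point $a$ with $F(a)<0$, joined to $y$ by a unique geodesic, whose direction $\zeta$ has $\angle(\zeta,\eta)<\delta$.

The function $G=d_a^2/2$ satisfies the hypothesis of Lemma 4.1, because $dF(\log a)\le F(a)<0$ at points of $S$. Therefore
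$$G(\gamma_i(t))\le G(y_i)-t\langle\log_{y_i}a,\eta_i\rangle+t^2 .$$
In the limit, $G(\gamma(t))\le G(y)-t|ya|\cos\delta+t^2$. First variation gives $\angle(\zeta,\eta')\le\delta$. Thus $\angle(\eta,\eta')\le2\delta$ for every $\delta$. ∎

## 5. The main estimate

**Proposition 5.1.** *Let $y_*=(x_*,z_*)\in S\setminus\{p\}$ and $b>z_*$, with $\{x_*\}\times[z_*,b]\subset V$. Let $q$ be a quadratic polynomial with $q''=\lambda>W(y_*)$. Suppose $z_*$ is the only minimum point of $W(x_*,\cdot)-q$ on $[z_*,b]$. Then*
$$g(x)=\min_{f(x)\le z\le b}\big(W(x,z)-q(z)\big)$$
*is $\lambda$-concave near $x_*$.*

*Proof.* The minimizing heights tend to $z_*$ as $x\to x_*$. Fix $\lambda_0\in(W(y_*),\lambda)$. Choose a small closed ball $B$ about $x_*$ such that all minimizing pairs $(x,z)$ with $x\in B$ lie in $V\setminus\{p\}$ and satisfy $z<b$ and $W<\lambda_0$. These pairs form a compact set. The competitor $(x',z+f(x')-f(x))$ shows that $g$ is locally Lipschitz.

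### Step 1. A discrete model

For small $\tau>0$ put
$$\beta=\tau^{-3},\qquad \varepsilon=e^{-\beta^2},\qquad s=\varepsilon e^{\beta F},\qquad \chi=\tau+\frac{d_p^2}{4\tau},\qquad \psi(t)=\frac1\tau\Big(\frac{\max(t,0)}{\min s}\Big)^3 .$$
Here $d_p$ is the distance in $Y$, and $\min s$ is taken over $\bar B(o,R)$. On this ball, both $s$ and its Lipschitz constant tend to $0$ with $\tau$.

A *chain* is a sequence $y_0,\dots,y_k$ in $\bar B(o,R)$, with $k\ge0$ arbitrary. It need not lie in $\Omega$. Set $\ell_j=|y_jy_{j+1}|$ and $t_j=\tau+\sum_{i<j}\ell_i$, and define
$$\Phi=\chi(y_0)+\sum_{j<k}\big[\ell_j+\varepsilon+\psi(\ell_j-s(y_j))\big].$$
Note that $\Phi\ge t_k$.

For $x\in B$, let $g_\tau(x)$ be the minimum of $\cosh\Phi-q(z)$ over chains ending at some $(x,z)$ with $z\le b$. The minimum is attained because $k\varepsilon\le\Phi$. We compare $g_\tau$ with $g$ as $\tau\to0$.

*Upper bound.* Raise an $\Omega$-geodesic from $p$ to $y$ by $\tau$. Divide it into as few arcs as possible of length at most $\varepsilon e^{\beta\tau}$. All $\psi$-terms of the resulting chain vanish, so
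$$\Phi\le d(y)+\tfrac54\tau+\varepsilon+d(y)e^{-\beta\tau}.$$
Hence $g_\tau\le g+o(1)$, uniformly on $B$.

*Lower bound.* Consider chains with bounded $\Phi$ whose endpoints tend to $y$. Then $y_0\to p$. Also $\ell_j<2s(y_j)$ for small $\tau$, since otherwise $\Phi\ge1/\tau$. For each $\delta>0$, the steps starting in $\{F\le-\delta\}$ have total length at most $2k\varepsilon e^{-\beta\delta}\to0$. So the broken geodesics subconverge to a path in $\Omega$ from $p$ to $y$, and $\liminf t_k\ge d(y)$.

It follows that $g_\tau\to g$ uniformly on $B$. Moreover, the endpoints of optimal chains subconverge to minimizing pairs $y$, and then both $\Phi$ and $t_k$ tend to $d(y)\in(0,R/5]$. An optimal chain has no step of length zero, since deleting it saves $\varepsilon$. So for small $\tau$ every optimal chain satisfies
$$\begin{gathered}k\ge1,\qquad y_j\in B(o,R/2),\qquad z(y_k)<b,\\ 0<\ell_j<2s(y_j),\qquad t_k<1,\qquad \sinh\Phi\,\coth t_k<\lambda_0 .\end{gathered}\tag{2}$$

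Fix such a $\tau$. Take it so small that also $\operatorname{Lip}s\le\frac14$ and, for all tangent vectors $v$,
$$\beta\nu|\bar v|^2+\tfrac12\beta^2dF(v)^2\ge40\,|v|^2/\tau^2.\tag{3}$$
This is possible because $|v|^2\le(1+2L^2)|\bar v|^2+2\,dF(v)^2$. It suffices to prove that $g_\tau$ is $\lambda$-concave in the interior of $B$.

### Step 2. There is at most one bad direction

Consider a sequence of chains converging in $Y^{k+1}$ to an optimal chain. Assume that at each of them the functions $\chi(y_0)$, $F(y_j)$ and $\ell_j$ are twice differentiable, and that $\nabla_{y_j}\Phi\to0$ for $j<k$. In this step, $o(1)$ refers to this sequence, with $\tau$ and $k$ fixed.

**Claim.** *There are uniformly bounded linear maps $w\mapsto\mathbf v=(v_0,\dots,v_k)$, with $v_k=w\in T_{y_k}Y$, such that*
$$\operatorname{Hess}(\cosh\Phi)(\mathbf v)\le(\lambda_0+o(1))|w|^2$$
*for all $w$ in a subspace of codimension at most one.*

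Let $e_j,e_j',J_j$ be given by Lemma 3.2 for $(y_j,y_{j+1})$. Put
$$\mu_j=\psi'(\ell_j-s(y_j))\ge0,\qquad \pi_0=\nabla\chi,\qquad\pi_{j+1}=(1+\mu_j)e_j'.$$
Then $\nabla_{y_k}\Phi=\pi_k$, and the assumption on the gradients reads
$$\pi_j=(1+\mu_j)e_j+\mu_j\nabla s(y_j)+o(1)\qquad(j<k).\tag{4}$$

Define the $v_j$ backwards. If $v_{j+1}=\alpha'e_j'+u$ with $u\perp e_j'$, set
$$v_j=\alpha e_j+\theta J_ju,\qquad\theta=\sinh t_j/\sinh t_{j+1},$$
where $\alpha$ is determined by
$$\alpha'-\alpha=ds(v_j).\tag{5}$$
Since $|\nabla s|\le\frac14$, this linear equation has a unique solution. It satisfies $|v_j|\le3|v_{j+1}|$ and $|\alpha'|\le2|v_j|$.

Normalize $|w|=1$ and put
$$Q_j=\coth t_j\,\big(|v_j|^2-\langle\pi_j,v_j\rangle^2\big).$$
We show that the Hessian $E_j$ of the $j$-th bracket of $\Phi$, evaluated on $\mathbf v$, satisfies
$$E_j\le Q_{j+1}-Q_j+o(1).\tag{6}$$

Write $\mu=\mu_j$, $v=v_j$, $s=s(y_j)$, $t=t_j$ and $t'=t_{j+1}$. By (2),
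$$I:=(\coth t'-\theta^2\coth t)|u|^2=\frac{\sinh2t'-\sinh2t}{2\sinh^2t}\,|\theta u|^2\le\frac{8s|v|^2}{\tau^2}.$$
Equation (5) makes the term containing $\psi''$ vanish. So Lemma 3.2 gives
$$E_j\le(1+\mu)I-\mu\operatorname{Hess}s(v).$$

By (4) and (5), $\langle\pi_j,v_j\rangle=\alpha+\mu\alpha'+o(1)$. Also $\langle\pi_{j+1},v_{j+1}\rangle=(1+\mu)\alpha'$. Since $\coth t'\le\coth t$, we obtain
$$\begin{aligned}Q_{j+1}-Q_j&=I-\coth t'\,(2\mu+\mu^2)\alpha'^2+\coth t\,(2\mu\alpha\alpha'+\mu^2\alpha'^2)+o(1)\\&\ge I-2\mu\coth t\;\alpha'\,ds(v)+o(1).\end{aligned}$$

As $\mu\ge0$, inequality (6) follows once $I+2\coth t\,|\alpha'ds(v)|\le\operatorname{Hess}s(v)$. Using $\coth t\le2/\tau$, the identity $ds=\beta s\,dF$, and (3), we find
$$\begin{aligned}I+2\coth t\,|\alpha'ds(v)|&\le s\Big(\frac{8|v|^2}{\tau^2}+\frac{8\beta|v|\,|dF(v)|}{\tau}\Big)\\&\le s\Big(\frac{40|v|^2}{\tau^2}+\frac{\beta^2dF(v)^2}{2}\Big)\\&\le s\big(\beta\nu|\bar v|^2+\beta^2dF(v)^2\big)\ \le\ \operatorname{Hess}s(v).\end{aligned}$$
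This proves (6).

Now impose on $w$ the single linear condition $\langle\pi_0,v_0\rangle=0$. By (A), $\operatorname{Hess}\chi(v_0)\le|v_0|^2/\tau\le Q_0$. Summing (6) gives $\operatorname{Hess}\Phi(\mathbf v)\le Q_k+o(1)$. Also $d\Phi(\mathbf v)=\langle\pi_k,w\rangle+o(1)$. Hence
$$\operatorname{Hess}(\cosh\Phi)(\mathbf v)\le\sinh\Phi\coth t_k+(\cosh\Phi-\sinh\Phi\coth t_k)\langle\pi_k,w\rangle^2+o(1).$$
The middle term is nonpositive because $t_k\le\Phi$. The Claim now follows from (2).

### Step 3. Concavity

The function $g_\tau$ is locally Lipschitz, as one sees by moving the last vertex. Suppose it is not $\lambda$-concave in the interior of $B$.

Then there are a unit-speed geodesic $c:[0,l]\to\operatorname{int}B$ and a polynomial $\phi$ with $\phi''=\lambda$ such that $g_\tau\circ c-\phi$ vanishes at both ends and is negative somewhere. By shortening $c$ and adjusting $\phi$, we may assume that $c$ is the only geodesic between its ends $a,a'$. Put
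$$T_N=N(d_a+d_{a'}-l)-\phi\circ d_a .$$
As $N\to\infty$, minimum points of $g_\tau+T_N$ on $B$ accumulate only at interior points of $c$.

For large $N$, take such a minimum point and an optimal chain for it. By (2), this chain is a local minimum on $Y^{k+1}$ of
$$H=\cosh\Phi-q(z(y_k))+T_N(\bar y_k).$$
Near the chain, $H$ is semiconcave. Indeed, $\chi$, $-s$ and the $\ell_j$ are semiconcave. The functions $\psi$, $\cosh$ and $t\mapsto Nt-\phi(t)$ are $C^2$ and nondecreasing on the relevant ranges.

Apply Lemma 3.1 in $Y^{k+1}$. Exclude the null set where one of $\chi(y_0)$, $F(y_j)$, $\ell_j$, $d_a(\bar y_k)$, $d_{a'}(\bar y_k)$ is not twice differentiable. We obtain a sequence as in Step 2, with $\nabla H\to0$ and $\operatorname{Hess}H\ge-o(1)$.

For our fixed $\tau$, both $\Phi$ and $\pi_k$ are bounded independently of $N$. So $\nabla_{y_k}H\to0$ gives $|\nabla d_a+\nabla d_{a'}|\le C/N$ at $\bar y_k$, with $C$ independent of $N$.

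Let $e=\nabla d_a$. Then $\operatorname{Hess}d_a(e)=0$, and (1) gives $\operatorname{Hess}d_{a'}(e)\le C/N^2$. Therefore
$$\operatorname{Hess}(T_N-q)(w)\le(-\lambda+C/N)|w|^2\qquad\text{for all }w\in\operatorname{span}(e,\partial_z).$$
This two-dimensional plane contains a unit vector $w$ of the subspace in the Claim. For the corresponding $\mathbf v$,
$$-o(1)\le\operatorname{Hess}H(\mathbf v)\le\lambda_0-\lambda+C/N+o(1).$$
This is a contradiction when $N$ is large. ∎

## 6. Curvature of concave graphs

**Lemma 6.1.** *Let $w$ be continuous on an open interval, and suppose that for every $t$,*
$$\liminf_{h\downarrow0}\frac{w(t+h)+w(t-h)-2w(t)}h\le0.\tag{7}$$
*Suppose there are countably many concave functions, each defined on an interval, whose graphs cover the graph of $w$. Then $w$ is concave.*

*Proof.* Otherwise $w$ lies somewhere below its chord on some $[a,b]$. Then, for all $m$ in an open interval, $w(t)-mt$ attains its minimum on $[a,b]$ at an interior point $t_m$. By (7), no interior point is a minimum point for two values of $m$.

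So the $t_m$ are distinct, and $w$ is strictly convex on the uncountable set $\{t_m\}$. But one of the concave functions agrees with $w$ at three of these points, which is impossible. ∎

**Proposition 6.2.** *In the setting of §4, suppose $\Gamma(d_xf)$ has nonnegative curvature for all $x\in B(\bar o,R)$. Then four-point comparison with curvature $-1$ holds for $d_S$ on $S\cap B(o,cR)$, where $c>0$ depends only on $L$.*

*Proof.* It suffices to prove $(W\circ\sigma)''\le W\circ\sigma$ for every $p\in S\cap V$ and every $\Omega$-geodesic $\sigma$ in $S\cap V$. This is clear if $p\in\sigma$. Otherwise we show that $W\circ\sigma$ is $\lambda$-concave for every $\lambda>\max W\circ\sigma$. Applied to short subarcs, this gives the inequality.

Fix $\delta>0$, put $\delta'=(1+L^2)\delta$, and let
$$w(t)=(W+\delta'z)(\sigma(t))-\lambda t^2/2 .$$
We verify the hypotheses of Lemma 6.1. Letting $\delta\to0$ then completes the proof.

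*Condition (7).* Blow up at $\sigma(t)$. By Lemma 4.2, the points $\sigma(t\pm r_i)$ subconverge to points $v_\pm$ that have the apex as a midpoint in $\Gamma$. In nonnegative curvature the Busemann function $b_\eta$ is concave. Hence $b_\eta(v_+)+b_\eta(v_-)\le0$. Lemma 4.2 and the concavity of $z\circ\sigma$ give (7).

*Construction of the covering functions.* Fix an interior point $y_*=(x_*,z_*)=\sigma(t_*)$. Take $\gamma$ from Lemma 4.3 and put $m=P(\gamma)\sinh d(y_*)$. Choose $q(z)=\lambda z^2/2+q_1z$, with $q_1$ rational, such that
$$m-\delta<q'(z_*)<m .$$
By Lemma 4.3, there is a rational $b>z_*$ for which the hypotheses of Proposition 5.1 hold.

Next we enlarge the obstacle to exclude shortest paths far from $\gamma$. Let $K\subset A$ be a small neighborhood of the projection $\bar\gamma$. Choose it to be a finite union of closed balls with rational radii and centers in a fixed countable dense set. Put
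$$\tilde f=f+c_0\min(\operatorname{dist}_K^2,1).$$
Here $c_0>0$ is independent of $K$, and is so small that $\tilde f$ satisfies the setting of §4 with the same $L$ and with $\nu/2$ in place of $\nu$.

Tildes denote the objects associated with $\tilde f$. We have $\tilde f=f$ near $x_*$, and $\gamma\subset\tilde S$. Also $\tilde W\ge W$ on $\tilde\Omega$, with equality at $y_*$. By Proposition 5.1,
$$g(x)=\min_{\tilde f(x)\le z\le b}\big(\tilde W(x,z)-q(z)\big)$$
is $\lambda$-concave near $x_*$, and $g(x_*)+q(z_*)=W(y_*)$.

For sufficiently small $K$, every $\tilde\Omega$-geodesic $\tilde\gamma$ from a point $y\in S$ near $y_*$ to $p$ satisfies
$$P(\tilde\gamma)\sinh\tilde d(y)<q'(z(y))+\delta.\tag{8}$$
To see this, first let $y=y_*$. Then $\tilde\gamma$ has length $d(y_*)$, so it is an $\Omega$-geodesic. Thus it lies in $S\cap\tilde\Omega$, that is, over $K$. As $K$ shrinks to $\bar\gamma$, such paths converge to $\gamma$. Upper semicontinuity of $P$ gives (8) at $y_*$ for small $K$. Fix such a $K$. Compactness and upper semicontinuity then give (8) for nearby $y$.

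*The hypothesis of Lemma 4.1.* We claim that
$$\langle\nabla g,\nabla f\rangle\le q'(f(x))+\delta'\tag{9}$$
at every $x$ near $x_*$ where $d_xg$ and $d_xf$ are linear. Let $y=(x,z)$ realize $g(x)$, and let $\tilde\gamma$ be an $\tilde\Omega$-geodesic from $y$ to $p$. Near $y$ in $\tilde\Omega$ we have $g+q\le\tilde W$, with equality at $y$.

Suppose first that $z>f(x)$. Let $\eta$ be the initial direction of $\tilde\gamma$. First variation in the direction $-\nabla F=(\nabla f,-1)$ gives
$$\langle\nabla g,\nabla f\rangle-q'(z)\le\sinh\tilde d(y)\,dF(\eta)<0 .$$
Since $z-f(x)\to0$ as $x\to x_*$, (9) follows.

Now suppose that $z=f(x)$. A blow-up direction of $\tilde\gamma$ has the form $\eta=(\xi,-P)$, where $P=P(\tilde\gamma)$ and $\langle\nabla f,\xi\rangle=-P$. Lemma 4.2 with $v=(\nabla f,|\nabla f|^2)$ gives
$$\langle\nabla g,\nabla f\rangle+q'(z)|\nabla f|^2\le P\sinh\tilde d(y)\,(1+|\nabla f|^2).$$
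Together with (8), this proves (9).

*Conclusion.* The function $G=g(x)+q(z)+\delta'z$ is $\lambda$-concave near $y_*$, and (9) says that $\langle\nabla G,\nabla F\rangle\ge0$. By Lemma 4.1, $G(\sigma(t))-\lambda t^2/2$ is concave on an interval about $t_*$, which we take to have rational endpoints. It agrees with $w$ at $t_*$.

This function is determined by $K$, $q_1$, $b$ and the interval. So only countably many such functions occur, and Lemma 6.1 applies. ∎

The hypothesis on tangent graphs always holds.

**Lemma 6.3.** *Let $T$ be an $n$-dimensional nonnegatively curved Euclidean cone without boundary. Let $h:T\to\mathbb R$ be Lipschitz, concave and homogeneous of degree one. Then $\Gamma(h)$ has nonnegative curvature.*

*Proof.* We use induction on $n$. For $n=1$ the graph is isometric to a line.

Let $n\ge2$. The function $f=h-\varepsilon|x|^2$ is $(-2\varepsilon)$-concave. For $x\ne0$ we have $T_xT=\mathbb R\times T'$, and $d_xf$ is linear on the radial line. Being concave and Lipschitz, it has the same constant slope $a$ on every parallel line. So $d_xf(t,v)=at+h_1(v)$, with $h_1$ concave and homogeneous.

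Along Lipschitz curves,
$$\dot t^2+|\dot v|^2+(a\dot t+\dot h_1)^2=(1+a^2)\Big(\dot t+\frac{a\dot h_1}{1+a^2}\Big)^2+|\dot v|^2+\frac{\dot h_1^2}{1+a^2}.$$
Hence $\Gamma(d_xf)$ is isometric to $\mathbb R\times\Gamma(h_1/\sqrt{1+a^2})$. This is nonnegatively curved by induction.

Take $o\in\Gamma(h)\setminus\{0\}$ and $R<\min(|\bar o|,\frac12)$. Extend $f$ from $B(\bar o,R)$ with the same Lipschitz constant and apply Proposition 6.2. The resulting neighborhood does not depend on small $\varepsilon$. As $\varepsilon\to0$, the graphs converge locally to $\Gamma(h)$, with bi-Lipschitz constants tending to $1$. So $\Gamma(h)$ satisfies comparison with curvature $-1$ in $B(o,cR)$.

Apply this to $(\theta o,\theta R)$ with $\theta<1$, and rescale. We get comparison with curvature $-\theta^2$ in the same neighborhood of $o$. Let $\theta\to0$.

So the cone $\Gamma(h)$ is locally nonnegatively curved off its apex. Its link is bi-Lipschitz to that of $T$, so it is compact and connected. If $n\ge3$, globalization shows that the link has curvature $\ge1$. If $n=2$, it is the circle bounding the link of the convex cone $\{z\le h\}$, so it has length at most $2\pi$ by (E). In both cases $\Gamma(h)$ has nonnegative curvature. ∎

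Proposition 6.2 and Lemma 6.3 give the following.

**Corollary 6.4.** *Let $A$ have curvature $\ge-1$ and no boundary. If $f$ is $(-\nu)$-concave on an open subset of $A$, with $\nu>0$, then $\Gamma(f)$ has locally curvature $\ge-1$.*

## 7. Proof of Theorem 1

Let $\kappa=-1$ and $x_0\in\partial X$. Near $x_0$ there is a $(-1)$-concave function $h$ with a strict maximum at $x_0$. This is due to Perelman and Kapovitch, and also follows from [N, Theorem B]. After adding a constant, $C=\{h\ge0\}$ is a compact convex neighborhood of $x_0$, with $0<h(x_0)\le\frac12$. Put
$$u=\sinh\operatorname{dist}_{\partial X},\qquad\varphi=\sqrt{hu},\qquad D=\{\varphi>0\},\qquad Z=C\setminus D .$$

Let $f=\log\varphi$ on $D$. By (E), along unit-speed geodesics in $D$ we have, in distributions,
$$\frac{\varphi''}{\varphi}=f''+(f')^2\le\frac12\Big(\frac{h''}h+\frac{u''}u\Big)\le-\frac12 .$$
So $f$ is $(-\frac12)$-concave. A nonconstant geodesic of $C$ either lies in $\partial X$ or has its interior in $D$. Hence $\varphi$ is concave along all geodesics of $C$.

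Consider
$$S_\varepsilon=\{(x,z)\in C\times\mathbb R:\varphi(x)=\varepsilon e^z\}.$$
This is the graph of $f-\log\varepsilon$ over $D$, which is a connected open subset of the double of $X$. The graph is closed in $C\times\mathbb R$, so it is complete in its length metric. By Corollary 6.4 and globalization, $S_\varepsilon$ has curvature $\ge-1$.

Let $E_\varepsilon=\{\varphi\le\varepsilon e^z\}\subset C\times\mathbb R$. The function $\varepsilon e^z-\varphi$ is convex. So, as in §4, shortest paths in $E_\varepsilon$ between points of $S_\varepsilon$ lie in $S_\varepsilon$.

For $x\in\partial X$ near $x_0$, let $x_\varepsilon$ be a point of $\{\varphi\ge\varepsilon e^z\}$ nearest to $(x,0)$. Then $x_\varepsilon\in S_\varepsilon$, the connecting geodesic lies in $E_\varepsilon$, and $x_\varepsilon\to(x,0)$ as $\varepsilon\to0$. Since $Z\times\{0\}\subset E_\varepsilon$, we obtain
$$\limsup_{\varepsilon\to0}d_{S_\varepsilon}(x_\varepsilon,x'_\varepsilon)\le d_Z(x,x').$$
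Conversely, the shortest paths in $S_\varepsilon$ between these points subconverge to paths in $Z\times\mathbb R$. Hence $d_{S_\varepsilon}(x_\varepsilon,x'_\varepsilon)\to d_Z(x,x')$.

Near $x_0$, the sets $Z$ and $\partial X$ coincide, and by (E) so do their length metrics. Four-point comparison passes to the limit. So $\partial X$ has locally curvature $\ge-1$, and globalization proves the theorem for $\kappa=-1$.

Scaling gives the theorem for every $\kappa<0$. Letting $\kappa\uparrow0$ gives it for $\kappa=0$.

For $\kappa>0$, scale so that $\kappa=1$. The cone over $X$ is nonnegatively curved, and its boundary is the cone over $\partial X$. By the case $\kappa=0$, the latter cone is nonnegatively curved. So $\partial X$ has locally curvature $\ge1$, and globalization applies again. ∎

## 8. Proof of Theorem 2

We use the gluing by minima from [N], together with the following result [N, Definition 1.1 and Proposition 1.2].

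> Given $x\in A$, points $x_i\to x$ in $A_i$, and $\varepsilon>0$, there is $R>0$ with the following property. For large $i$, there are $2R$-Lipschitz, $(-2+\varepsilon)$-concave functions $N_i$ on $B(x_i,R)$ with $N_i(x_i)=0$ and $N_i\ge-d_{x_i}^2-o(1)$.

Choose $r$ so that $f$ is $\lambda$-concave near $K_2=\bar B(K,2r)$, and put $K_1=\bar B(K,r)$. Fix $\delta>0$. For small $t>0$ define
$$f^t(x)=\min_{a\in K_2}\Big(f(a)+\frac{|ax|^2}{2t}\Big).$$
Then $f^t\to f$ uniformly on $K_2$ as $t\to0$.

Let $a$ be a minimum point for $x\in K_1$. Then $|ax|=O(t)$, and by (C), $d_af=\langle\log_ax,\cdot\rangle/t$ is linear. For $|xy|\le t$, apply (B) at $a$ with $v=\log_ay-\log_ax$, for unit time. Use the endpoint as a competitor for $f^t(y)$. This gives
$$f^t(y)\le f(a)+\frac{|ay|^2}{2t}-\frac12\Big(\frac1t-\lambda-O(t)\Big)|v|^2 .$$
By (A), $|v|\ge(1-O(t^2))|xy|$. So for small $t$, uniformly in $x$,
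$$f^t(y)\le f(a)+\frac{|ay|^2}{2t}-\frac12\Big(\frac1t-\lambda-\frac\delta2\Big)|xy|^2,\tag{10}$$
with equality at $y=x$.

Take $\varepsilon$ small compared with $t\delta$, and take $a_i\to a$ and $r_x<\min(R,t)$. On $B(x_i,r_x)$ define
$$G_{x,i}=f(a)+\frac{d_{a_i}^2}{2t}+\frac12\Big(\frac1t-\lambda-\delta\Big)N_i-\frac{\delta r_x^2}{32}.$$
This function is $(\lambda+2\delta)$-concave. Transfer $f^t$ to $A_i$ by Gromov–Hausdorff approximations. Then (10) gives
$$G_{x,i}\ge f^t+\frac{\delta\, d_{x_i}^2}4-\frac{\delta r_x^2}{32}-o(1).$$
So for large $i$, $G_{x,i}>f^t$ outside $B(x_i,r_x/2)$. On the other hand, $G_{x,i}(x_i)\to f^t(x)-\delta r_x^2/32$. By the uniform Lipschitz bound, $G_{x,i}<f^t$ on a ball $B(x_i,2r_x')$, with $r_x'>0$ independent of $i$.

Cover $K_1$ by finitely many balls $B(x,r_x')$. At each point of the $r$-neighborhood of $K$ in $A_i$, let $f_i$ be the minimum of the corresponding $G_{x,i}$ that are defined there. No function realizes this minimum in the outer half of its ball. So $f_i$ is locally a finite minimum of $(\lambda+2\delta)$-concave functions, and is itself $(\lambda+2\delta)$-concave. Also $f^t-\delta\le f_i\le f^t$. A diagonal choice of $\delta,t\to0$ proves the first assertion.

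For the second assertion, take $K=C$ and $C_i=\{f_i\ge0\}$. The set $\{f>0\}$ is dense in $C$ by concavity, and $f$ has no local minimum by (C). So $C_i\to C$ and $\partial C_i\to\partial C$.

Geodesics between points of $C_i$ subconverge to geodesics in $C$. For large $i$ they therefore stay in the domain of $f_i$, and then in $C_i$ by concavity. Thus $C_i$ is convex. ∎
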